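# Graspers generate the paths in the Taylor tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kosanović showed that grasper surgery gives a right inverse to the evaluation map on the lowest homotopy group of each layer of the embedding tower of an arc or a circle. In dimensions $d\geq4$ it is also a left inverse, by the Goodwillie–Klein theorem. We prove the corresponding statement in dimension three, where that theorem does not apply, for every compact $1$-manifold. It follows that the components of the $n$-th stage of the tower are exactly the $C_n$-equivalence classes of links, in any compact oriented $3$-manifold. For long knots this proves the conjecture of Budney, Conant, Scannell and Sinha that the tower is a universal additive Vassiliev invariant over $\mathbb Z$. For $d\geq4$ we extend the realisation theorem to unions of arcs and to the optimal range of degrees.

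## 1. Introduction

Let $C$ be a compact oriented $1$-manifold and $M$ a compact connected smooth manifold of dimension $d\geq3$, oriented if $d=3$. Let $E=\mathrm{Emb}_\partial(C,M)$ be the space of neat embeddings with a fixed boundary condition. We call its points *links*.

For $d=3$, a generic path of immersions between two links consists of isotopies and crossing changes. Both sides of this observation are the first terms of a sequence. The space of immersions is the first stage of the Goodwillie–Weiss tower
$$\mathrm{ev}_n\colon E\to T_n,\qquad \cdots\to T_{n+1}\to T_n\to\cdots\to T_1 .$$
The crossing change is the first of the $C_n$-moves of Gusarov and Habiro [Gus00, Hab00]. These band-sum $n+1$ strands into an iterated Bing double of the Hopf link, and together with isotopy they generate *$C_n$-equivalence*. We show that the observation persists for every $n$.

### 1.1 The main results

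Fix a link $K$ as basepoint and put
$$H_n=\mathrm{hofib}(E\to T_n),\qquad \mathsf F_{n+1}=\mathrm{hofib}(T_{n+1}\to T_n).$$
Thus $\pi_kH_n=\pi_{k+1}(T_n,E)$, and there is a map $\mathrm{ev}^{rel}_{n+1}\colon H_n\to\mathsf F_{n+1}$. For an arc, the lowest homotopy group of the layer is the group of decorated Lie trees
$$\pi_{n(d-3)}\mathsf F_{n+1}\cong\mathrm{Lie}_{\pi_1M}(n)=\mathrm{Lie}(n)\otimes\mathbb Z[(\pi_1M)^n].$$
For a union of arcs there is one such summand for each *type*, that is, for each way of distributing $n+1$ unlabelled points among the arcs.

The main theorem of [Kos24b] constructs, for $d\geq4$ and connected $C$, a map $\mathfrak r_n\colon\mathrm{Lie}_{\pi_1M}(n)\to\pi_{n(d-3)}H_n$ with $\mathrm{ev}^{rel}_{n+1}\circ\mathfrak r_n=\mathrm{Id}$. It is given by surgery along a *grasper* of degree $n$, a ball meeting $K$ in $n+1$ arcs. That $\mathfrak r_n$ is onto follows from the convergence theorem [GK15], which excludes $d=3$. For arcs in dimension three, the realisation statement is in [Kos24a], and the converse was left open.

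In our model for $d=3$, a grasper surgery inserts a Brunnian pure braid on $n+1$ strands. It comes with a canonical path in $T_n$ (Section 4).

**Theorem 1.1.** *Let $M$ be a compact connected oriented $3$-manifold, $C$ any compact $1$-manifold, and $n\geq1$.*

1. *Every component of $T_n$ contains the image of a link.*
2. *Every path in $T_n$ between two links is homotopic, relative to its endpoints, to a concatenation of isotopies and grasper surgeries of degree $n$.*
3. *For every basepoint $K$, the map $\mathrm{ev}^{rel}_{n+1}$ induces a bijection*
$$\pi_1(T_n,E)\big/(\text{surgeries of degree }n+1)\ \xrightarrow{\ \cong\ }\ \pi_1(T_n,T_{n+1}).$$
*Its inverse $\mathfrak r_n$ is given by surgery along disjoint graspers of degree $n$.*

In higher dimensions we let the grasper itself vary.

**Theorem 1.2.** *Let $d\geq4$ and $n\geq2$, and let $C$ be a union of arcs. There is a space $\mathcal G$ of graspers for which surgery defines a map*
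$$\mathfrak r_n\colon\ \mathcal G_+\wedge\bigvee_{(n-1)!}S^{n(d-3)}\longrightarrow H_n$$
*such that $\mathrm{ev}^{rel}_{n+1}\circ\mathfrak r_n$ is $(n+1)(d-3)$-connected.*

*Hence for $0\le m<d-3$ grasper surgery gives a homomorphism*
$$\mathfrak r_n^m\colon\pi_{n(d-3)+m}\mathsf F_{n+1}\to\pi_{n(d-3)+m}H_n\quad\text{with}\quad\mathrm{ev}^{rel}_{n+1}\circ\mathfrak r_n^m=\mathrm{Id},$$
*and for $m=d-3$ it still realises every class in the layer. For $m=d-2$ the map $\mathrm{ev}^{rel}_{n+1}$ is in general not onto.*

This answers, for $n\ge2$, the question on intermediate degrees in [Kos24b, §1.4]. The case $n=1$ lies in the metastable range studied by Dax [Dax72].

### 1.2 Consequences

**Corollary 1.3.** *In the setting of Theorem 1.1, $\mathrm{ev}_n$ induces a bijection*
$$\pi_0\mathrm{Emb}_\partial(C,M)/(C_n\text{-equivalence})\ \xrightarrow{\ \cong\ }\ \pi_0T_n .$$
*Moreover, the link produced by $\mathfrak r_n(F)$ is $C_{n+1}$-equivalent to $K$ if and only if $F$ lies in the image of the connecting map $\delta_n\colon\pi_1T_n\to\pi_0\mathsf F_{n+1}$.*

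The next statement is the conjecture of Budney, Conant, Scannell and Sinha [BCSS05].

**Corollary 1.4.** *For all $n\geq1$, the map $\pi_0\mathrm{Emb}_\partial(D^1,D^3)\to\pi_0T_n$ is a universal additive Vassiliev invariant of type $\le n-1$ over $\mathbb Z$. Two long knots have the same image if and only if all invariants of type $\leq n-1$, with values in any abelian group, agree on them.*

### 1.3 Related work

*Long knots.* The case $n=3$ of Corollary 1.4 is in [BCSS05]. Volić [Vol06] showed that real finite type invariants factor through the tower. Invariance of $\pi_0\mathrm{ev}_n$ under $C_n$-moves is due to Budney, Conant, Koytcheff and Sinha [BCKS17]. Kosanović [Kos24a] proved invariance and surjectivity for an arc in any oriented $3$-manifold. Using the vanishing of differentials found by Boavida de Brito and Horel [BH21], she deduced the conjecture over $\mathbb Q$, over the $p$-adic integers for $n\le p+2$, and over $\mathbb Z$ for $n\le7$. Our proof uses no information about differentials.

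*Links.* The tower for string links detects Milnor invariants [Jin25]. We compute in the layers using Koschorke's $\kappa$-invariant [Ksc97], whose relation to the tower is discussed in [CKKS17].

*Braids and claspers.* Inserting pure braid commutators is an idea of Stanford [Sta96], and families of braids are used to produce families of string links in [KKV21]. Habiro proved that a homotopy of a degree $n$ clasper changes the link by $C_{n+1}$-moves [Hab00, §4]. Lemma 6.3 and Proposition 6.5 are versions of his argument which also keep track of paths in the tower.

*Higher dimensions.* A recent survey is [Kos26]. An elementary proof of convergence in codimension at least three is outlined in [JS26].

### 1.4 Open questions

We do not compute the image of $\delta_n$. For long knots the first differential imposes the $\mathrm{STU}^2$ relations [Con08]. By Corollary 1.3, the following two questions are equivalent.

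**Question 1.5.** Is the group of $C_n$-trivial long knots modulo $C_{n+1}$-equivalence equal to $\mathrm{Lie}(n)/\mathrm{STU}^2$? Do all higher differentials into $\pi_0\mathsf F_{n+1}$ vanish over $\mathbb Z$?

## 2. Overview and examples

### 2.1 Outline of the proof

The main point is Theorem 1.1(2). We prove it for unions of arcs by induction on $n$. Suppose we are given a path in $T_{n+1}$ between two links.

**Step 1.** By induction, its image in $T_n$ is a word in isotopies and surgeries of degree $n$. Passing a grasper through the link is a surgery of degree $n+1$ (Lemma 6.3). Modulo such surgeries, the graspers in the word can therefore be made disjoint.

**Step 2.** Since the path lifts to $T_{n+1}$, the trees of these graspers add up to zero. We cancel them geometrically (Proposition 6.5).

**Step 3.** What remains is a loop in the layer $\mathsf F_{n+1}$. The group $\pi_1\mathsf F_{n+1}$ is obtained from $\pi_0\mathsf F_{n+1}$ by Whitehead products and by composition with the Hopf map $\eta$ (Lemma 5.2).

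**Step 4.** The Whitehead products are realised by moving one grasper around a loop, and $\eta$ by exchanging two equal graspers. These motions pass through the link finitely often, so they are words in isotopies and surgeries of degree $n+1$ (Proposition 6.6).

Because the induction concerns paths rather than components, it only ever involves $\pi_0$ and $\pi_1$ of a single layer.

### 2.2 Examples

For $n=1$ the inserted braid is a power of the full twist on two strands, and we recover crossing changes. For $n=2$ the basic braid is the commutator whose closure is the Borromean rings. Theorem 1.1 then says that $\pi_1T_2$ is generated by closed sequences of isotopies and Borromean-type insertions.

## 3. Preliminaries

We write $[n]=\{0,\dots,n\}$ and $I=[0,1]$, and compose paths from left to right. Equivalences are weak homotopy equivalences.

### 3.1 The tower

We regard $E$, $T_n$ and $\mathsf F_{n+1}$ as contravariant functors of compact $1$-dimensional submanifolds $U\subseteq C$ that contain a collar of $\partial C$. If the argument is omitted, it is $C$.

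A *puncture system of degree $n$* is a tuple $A=(A_0,\dots,A_n)$ of open subsets of $C$, each with finitely many components, whose closures are disjoint and miss $\partial C$. Write $A_S=\bigcup_{i\in S}A_i$. For a functor $\Phi$ put
$$P_A\Phi(U)=\operatorname*{holim}_{\emptyset\neq S\subseteq[n]}\Phi(U\setminus A_S),\qquad \Phi^A(U)=\mathrm{hofib}_K\big(\Phi(U)\to P_A\Phi(U)\big).$$
A point of $P_AE$ is a family $f_u$, $u\in\Delta^n$, where $f_u$ embeds the complement of those $A_i$ with $u_i>0$. A point $\gamma\in E^A$ is a path in $P_AE$ from $K$ to a link $K_\gamma$.

We use the following results of Weiss [Wei99].

**(T1)** $T_1$ is the space of immersions. The functor $T_n$ is *polynomial of degree $\le n$*: the map $T_n\to P_AT_n$ is an equivalence for every $A$ of degree $n$. It agrees with $E$ on unions of a collar and at most $n$ intervals. Every polynomial functor of degree $\le n$ is the homotopy limit of its values on such unions.

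**(T2)** $\mathsf F_{n+1}(U)$ is naturally equivalent to a space of sections of a fibration over the space of $(n+1)$-element subsets $x\subset U$. The sections are required to be trivial near the fat diagonal and near $\partial C$. The fibre over $x$ is the total homotopy fibre $Z=\mathrm{tofib}_{R\subseteq x}\mathrm{Emb}(R,M)$.

Let $\Pi_n$ be the groupoid whose objects are links and whose morphisms are homotopy classes of paths in $T_n$. By (T1), a path between links in $P_AE$ defines a morphism of $\Pi_n$, and we obtain a map $E^A\to H_n$. Permuting or enlarging the $A_i$ does not change the morphism. Omitting $A_n$ gives its image in $\Pi_{n-1}$.

A morphism $\gamma$ of $\Pi_n$ starting at $K$ has an *obstruction class* $o(\gamma)\in\pi_0\mathsf F_{n+1}$, its image under $\mathrm{ev}^{rel}_{n+1}$. By the definition of a homotopy fibre,
$$o(\gamma)=o(\gamma')\iff\gamma^{-1}\gamma'\text{ lifts to }\Pi_{n+1}.\tag{3.1}$$

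Put $L_A=T_{n+1}^A$. Since $T_n^A$ is contractible, $L_A\simeq\mathsf F_{n+1}^A$. By naturality, the composite $E^A\to H_n\to\mathsf F_{n+1}$ agrees with $E^A\to L_A\to\mathsf F_{n+1}$. By (T2), $L_A$ is the space of sections supported on $\prod A_i$, and the last map extends them trivially.

### 3.2 The $\kappa$-invariant

Call $A$ *simple* if each $A_i$ is a single interval. In that case choose disjoint compact intervals $V_i$ with $\overline{A_i}\subset\operatorname{int}V_i$, and let $V$ be their disjoint union with a small collar of $\partial C$. Then $A^+=(A_0,\dots,A_n,C\setminus V)$ is a puncture system of degree $n+1$. By (T1), restriction is an equivalence
$$L_A\xrightarrow{\ \simeq\ }T^A_{n+1}(V).\tag{3.2}$$
So the map $E^A\to L_A$ factors through $E^A(V)$, where the rest of the link has been forgotten.

Let $Q=\prod V_i$ and $X=\mathrm{Conf}_{n+1}(M)$, the ordered configuration space. An embedding $f$ of $V$ gives a map $f^\times\colon Q\to X$. Choose $u\colon\partial Q\to\Delta^n$ with $u_i$ supported near $\{x_i\in\partial V_i\}$. For a path $\gamma\in E^A(V)$ from $K$ to $f$, define
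$$\kappa(\gamma)\colon\partial(Q\times I)\to X$$
to be $K^\times$ on the bottom, $f^\times$ on the top, and $(x,t)\mapsto\gamma(t)_{u(x)}^\times(x)$ on the sides. The bottom is contractible and the map on it is fixed, so we regard $\kappa(\gamma)$ as a point of $\Omega^{n+1}X$. Basepoints in $X$ are transported along $K^\times$.

**Lemma 3.1.** *For simple $A$ there is an equivalence $L_A\simeq\Omega^{n+1}Z$ under which the composite $E^A(V)\to\Omega^{n+1}Z\to\Omega^{n+1}X$ is $\kappa$.*

*Proof.* The equivalence is given by (T2), since $\prod A_i$ is an $(n+1)$-cell. The functor $\Psi(U)=\mathrm{Map}(\prod_i(U\cap V_i),X)$ is polynomial of degree $\le n+1$. Hence $f\mapsto f^\times$ factors through $T_{n+1}$. The resulting transformation $\mathsf F_{n+1}\to\Psi$ restricts a section to $\prod(U\cap V_i)$ and applies $Z\to X$. Indeed, this is its definition on neighbourhoods of at most $n+1$ points, and these determine it by (T1). Finally, $\Psi^A(V)$ is the homotopy fibre of $\mathrm{Map}(Q,X)\to\mathrm{Map}(\partial Q,X)$, the identification being given by the partition of unity $u$. This yields the formula for $\kappa$. ∎

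### 3.3 The homotopy groups of the layer

Choose $x_i\in A_i$ and put $p_i=K(x_i)$. The space $Z$ is the total fibre of the cube of complements in $M$ of the subsets of $\{p_1,\dots,p_n\}$, based at $p_0$. It is $n(d-2)$-connected by the higher Blakers–Massey theorem [Goo92].

Suppose that $\partial M\neq\emptyset$. Then $N=M\setminus\{p_1,\dots,p_n\}\simeq M\vee\bigvee_nS^{d-1}$, the maps of the cube collapse spheres, and the map forgetting the $0$-th point of $X$ has a homotopy section. Therefore $\pi_*Z\subseteq\pi_*N\subseteq\pi_*X$.

Let $Y_i$ be the space of paths in $M$ from $p_0$ to $p_i$. Put $Y=\prod_{i=1}^n Y_i$ and $W_i=(Y_i)_+\wedge S^{d-2}$. Attaching whiskers to the $i$-th sphere defines a map $\Sigma W_i\to N$. The Hilton–Milnor–Gray theorem ([Gra71], applied as in [Kos24a]) gives
$$\pi_*Z\cong\bigoplus_w\pi_*\Sigma\, w(W_1,\dots,W_n).\tag{3.3}$$
Here $w$ runs over the words of a Hall basis that contain all $n$ letters, $w(W_1,\dots,W_n)$ is the corresponding smash product, and the summands are included by generalised Whitehead products. There are $(n-1)!$ words of length $n$, each contributing the homotopy of $Y_+\wedge S^{n(d-2)+1}$. Longer words contribute only in degrees above $(n+1)(d-2)$.

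If $C$ is a union of arcs, the configuration space in (T2) is a union of open cells, one for each type $\nu$. Choosing a simple system $A^\nu$ of each type, we get
$$\mathsf F_{n+1}\simeq\prod_\nu L_{A^\nu}.\tag{3.4}$$

## 4. The realisation map

### 4.1 The model cylinder

Let $D=D^{d-1}$, and choose collinear interior points $q_0,\dots,q_n$. The cylinder $\mathbb B=D\times[-1,1]$ has *strands* $a_i=q_i\times[-1,1]$. Its *spine* is the segment in $D\times0$ spanned by the points $(q_i,0)$.

A *braid* is the graph of a smooth loop of configurations in $\operatorname{int}D$, based at $(q_i)$ and stationary near the ends. Families of braids are understood to be stationary outside a common smaller interval, the *moving part*. Let $\mathcal B_S$ be the space of braids on the strands not in $S$, and put
$$\mathrm{Br}_n=\operatorname*{tofib}_{S\subseteq[n]}\mathcal B_S .$$
The formula of Section 3.2 gives a map $\kappa\colon\mathrm{Br}_n\to\Omega^{n+1}\mathrm{Conf}_{n+1}(\mathbb B)$.

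### 4.2 Graspers and surgery

**Definition 4.1.** A *grasper of degree $n$* on $K$ is an embedding $G\colon\mathbb B\to\operatorname{int}M$ whose image meets $K(C)$ exactly in the strands $G(a_i)$, with $K$ running upwards along each.

Fix a simple system $A$, and $V$ as above. A *loose grasper* is defined in the same way with $K(V)$ in place of $K(C)$, and with $G(a_i)\subset K(A_i)$. So a loose grasper may intersect $K(C\setminus V)$ arbitrarily. Its *decoration* is the element of $\pi_0Y$ given by the paths along the spine from strand $0$ to the other strands.

This is a variant of the definition in [Kos24b], where the strand $a_0$ lies in the boundary of the ball. Using braids has the advantage that all inserted families are automatically embedded.

Inserting braids by means of $G$ defines a map of cubes $\mathcal B_S\to E(V\setminus A_S)$. Thus a loose grasper $G$ and a point $b\in\mathrm{Br}_n$ give a point
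$$\gamma_{G,b}\in E^A(V),$$
the *surgery along $G$ with label $b$*. If $G$ is a grasper, this point lies in $E^A$, and so defines a point of $H_n$.

Let $J_i=K^{-1}G(a_i)$. Extend $u$ over $Q\setminus\operatorname{int}\prod J_i$ so that it is the model function on $\partial\prod J_i$, and so that $u_i$ vanishes when $x_i$ is near the moving part of $J_i$. The choices form a nonempty convex set. The formula for $\kappa(\gamma_{G,b})$ then makes sense on the complement of the box $\prod J_i\times I$ in $Q\times I$. On the boundary of this box it equals $G\circ\kappa(b)$. Hence, continuously in $G$ and $b$,
$$\kappa(\gamma_{G,b})\simeq G\circ\kappa(b).\tag{4.1}$$

Call $G$ *pinned* if $G(q_i,0)=p_i$ for all $i$, and the derivative at $(q_0,0)$ sends the coordinate vectors to positive multiples of a fixed frame. Let $\mathcal E^\flat$ be the space of pinned loose graspers, and $\mathcal G^\flat\subset\mathcal E^\flat$ the subspace of graspers.

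**Lemma 4.2.** *The map $\mathcal E^\flat\to Y$ is $(d-2)$-connected, and $\mathcal G^\flat\to\mathcal E^\flat$ is $(d-3)$-connected.*

*For $d=3$, two orientation-preserving loose graspers with the same decoration are joined by a path of loose graspers. Each lies on a loop along which the normal frame of strand $0$ makes one full turn.*

*Proof.* The choice of the parametrised strands in $K(A_i)$ is contractible, so fix it. We may also drop the condition that $G$ avoid the rest of $K(V)$. Indeed, a compact family satisfies this condition for some smaller $V'$, and an ambient isotopy along $K$, fixed on the strands, stretches $K(V')$ over $K(V)$.

Now restrict embeddings of $\mathbb B$ that are pinned at $(q_0,0)$ to their strands. This is a fibration with contractible total space. Its base is equivalent to the space of configurations of $n$ points with tangent directions in $M\setminus p_0$. So $\mathcal E^\flat$ is a path space of this configuration space, whose map to $M^n$ is $(d-1)$-connected. This proves the first claim.

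In a generic family of dimension at most $d-3$, the spine misses $K(C\setminus V)$. Shrinking the cylinder towards the spine then makes it a grasper. This proves the second claim.

For $d=3$, the space of orientation-preserving loose graspers fibres, up to equivalence, over $SO(2)$ with fibre $\mathcal E^\flat$. The components of the fibre are distinguished by the decoration, which is defined on the total space. The last two claims follow from the exact sequence of this fibration. ∎

## 5. Relation to Samelson and Whitehead products

### 5.1 The lowest group

Let $\mathsf x_i\in\pi_{d-3}\Omega(D\setminus\{q_1,\dots,q_n\})$ be the class in which strand $0$ encircles strand $i$. For a permutation $\sigma$ of $\{2,\dots,n\}$, form the Samelson product
$$\beta_\sigma=[\mathsf x_{\sigma(n)},[\dots,[\mathsf x_{\sigma(2)},\mathsf x_1]\dots]].$$
For $d=3$ this is a group commutator. It vanishes when any $q_i$ is filled in. Since the cube of wedges of spheres is split, $\beta_\sigma$ lifts uniquely to its total fibre. This defines $\beta_\sigma\in\pi_{n(d-3)}\mathrm{Br}_n$, represented by a family in which only strand $0$ moves.

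The count in the next proof follows Koschorke's interpretation of Milnor invariants [Ksc97]. The lemma plays the role of the detection theorems of [Kos24a, Kos24b].

**Lemma 5.1.** *The classes $\kappa(\beta_\sigma)$ form a basis of $\mathrm{Lie}(n)$, the group $\pi_{n(d-2)+1}Z$ for $M=\mathbb B$. If $\partial M\neq\emptyset$ and $G$ runs over one loose grasper of each decoration, then the classes $\kappa(\gamma_{G,\beta_\sigma})$ form a basis of $\pi_{n(d-2)+1}Z$.*

*Proof.* The map $\kappa(\beta_\tau)$ lands in the space of configurations $(y,(q_1,x_1),\dots,(q_n,x_n))$ in $\mathbb R^d$, which is equivalent to $\bigvee_nS^{d-1}$. Choose disjoint rays $r_i\subset\mathbb R^{d-1}\setminus q_0$ starting at the $q_i$. The *walls* $\{y\in r_i\times x_i\}$ are disjoint closed submanifolds of codimension $d-1$.

Consider a family of paths with endpoints in the contractible set $\{y\in a_0\}$, parametrised by a closed oriented $n(d-2)$-manifold. Count, with signs, the parameters and times $s_1<\dots<s_n$ at which the path meets the walls $\sigma(n),\dots,\sigma(2),1$ in this order. As the walls are disjoint, the count is a bordism invariant. It defines a homomorphism $\lambda_\sigma\colon\mathrm{Lie}(n)\to\mathbb Z$.

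Using $x_0$ as time, $\kappa(\beta_\tau)$ is such a family, parametrised by $S^{n(d-3)}\times\partial([-1,1]^n\times I)$. On the bottom face the path meets no wall. On a side face $x_i=\pm1$ it misses wall $i$. On the top face it meets wall $i$ at time $s$ exactly when $x_i=s$ and the loop in the family $\beta_\tau$ lies on $r_i$ at time $s$.

So $\lambda_\sigma\kappa(\beta_\tau)$ is, up to sign, the coefficient of $\mathsf x_{\sigma(n)}\cdots\mathsf x_{\sigma(2)}\mathsf x_1$ in the expansion of the bracket $\beta_\tau$ in the tensor algebra. (For $d=3$ this is the Magnus expansion.) The coefficient is $\pm\delta_{\sigma\tau}$. Since $\mathrm{Lie}(n)$ is free of rank $(n-1)!$, the first claim follows. The second follows from (4.1) and (3.3). ∎

### 5.2 The next group in dimension three

We use the following fact [Whi46, Whi78]. Let $v\in\pi_kX$ with $k\ge2$, and identify $\pi_1(\Omega^kX,v)$ with $\pi_{k+1}X$ by translation.

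**(W)** The boundary map of the evaluation fibration $\mathrm{Map}(S^k,X)\to X$ sends $\alpha\in\pi_2X$ to $\pm[\alpha,v]$. Equivalently, this is the class obtained by moving a whisker of $v$ through the loop $\alpha\in\pi_1\Omega X$.

**Lemma 5.2.** *Let $d=3$ and $\partial M\neq\emptyset$. Every element of $\pi_{n+2}Z\subseteq\pi_{n+2}X$ is a linear combination of classes $[\alpha,v]$ and $v\circ\eta$, where $\alpha\in\pi_2X$ and $v$ belongs to a given basis of $\pi_{n+1}Z$.*

*Proof.* We have $(v+v')\eta=v\eta+v'\eta$, with the extra term $[v,v']$ if $n=1$. So we may allow all $v\in\pi_{n+1}Z$. Let $\Lambda_0$ be the span of the classes $[\alpha,v]$.

A *meridian* $y_i\in\pi_2N$ is a small sphere around $p_i$ with any whisker. We first claim that $\pi_{n+2}Z$ is generated by:

* (a) the classes $v\circ\eta$;
* (b) brackets of $n+1$ meridians in which every index $1,\dots,n$ occurs;
* (c) brackets $w(y_1,\dots,[\xi,y_i],\dots,y_n)$ with $w$ multilinear and $\xi\in\pi_2M$.

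Indeed, in (3.3) the words of length $n+1$ give (b). For a word of length $n$, the kernel of the Hurewicz map $\pi_{n+2}(Y_+\wedge S^{n+1})\to H_1Y$ is generated by (a). The group $H_1Y$ is generated by loops of a single whisker, and these give (c) by (W). It remains to show that (b) and (c) lie in $\Lambda_0$.

For an arc $c$ from $p_i$ to $p_k$, let $t^c_{ik}\in\pi_2X$ be the image of a generator of $\pi_2\mathrm{Conf}_2(B)$, where $B$ is a thin ball around $c$. The meridians are the classes $\pm t_{0i}^c$. By general position, $\pi_2X\to(\pi_2M)^{n+1}$ is onto, and its kernel is spanned by the $t^c_{ik}$. For distinct $i,j,k\geq1$ we have
$$[t^c_{ik},y_j]=0,\qquad[t^c_{ik},y_i]=\pm[y_k',y_i],\tag{5.1}$$
where the whisker of $y_k'$ is that of $y_i$ followed by $c$. The first relation holds because the classes are supported in disjoint balls. The second is the Yang–Baxter relation in $\mathrm{Conf}_3(\mathbb R^3)$ [FH01], transported by a ball containing both arcs. Recall also that $[\alpha,-]$ is a derivation up to signs.

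*Type (b).* Let $k$ be the repeated index, with meridians $y_k$ and $y_k'$. By antisymmetry and the Jacobi identity, trees are spanned by caterpillars with any two prescribed end leaves. So it suffices to treat
$$z=\big[\,\mathrm{ad}(y_{i_1})\cdots\mathrm{ad}(y_{i_r})\,y_k',\ \ \mathrm{ad}(y_{j_1})\cdots\mathrm{ad}(y_{j_s})\,y_k\,\big].$$
If $r=0$, then $z\in\Lambda_0$ by definition. Otherwise put $i=i_r$ and
$$v=\big[\,\mathrm{ad}(y_{i_1})\cdots\mathrm{ad}(y_{i_{r-1}})\,y_i,\ \ \mathrm{ad}(y_{j_1})\cdots\mathrm{ad}(y_{j_s})\,y_k\,\big].$$
Choose $c$ with $[t_{ik}^c,y_i]=\pm[y_i,y_k']$. Then $[t_{ik}^c,y_k]=\pm[y_k,y_i']$ for some meridian $y_i'$, and
$$[t^c_{ik},v]=\pm z\pm\big[\,\mathrm{ad}(y_{i_1})\cdots\mathrm{ad}(y_{i_{r-1}})\,y_i,\ \ \mathrm{ad}(y_{j_1})\cdots\mathrm{ad}(y_{j_s})\,\mathrm{ad}(y_k)\,y_i'\,\big].$$
The last bracket has the form of $z$, with repeated index $i$ and with $r-1$ in place of $r$. By induction, $z\in\Lambda_0$.

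*Type (c).* Let $\alpha\in\pi_2X$ have components $\xi_0,\dots,\xi_n$, transported to $p_0$ along the whiskers of $y_1,\dots,y_n$. We claim that
$$[\alpha,y_j]\equiv[\xi_0-\xi_j,y_j]\tag{5.2}$$
modulo brackets of $y_j$ with meridians. By (5.1) we may replace $\alpha$ by any class with the same components. Since $M$ is parallelisable, a tuple with $\xi_0=\xi_j$ is realised by moving a small ball that contains $p_0$, $p_j$ and $y_j$, while the other points move outside it. For this choice the Whitehead product vanishes. The general case follows by adding a class in $\pi_2N$.

Now take $\xi_i=-\xi$ and all other components zero. By (5.2), $[\alpha,w(y_1,\dots,y_n)]$ is, up to sign, the given class (c) plus classes of type (b). ∎

The next lemma is a form of the classical fact that exchanging two framed points represents $\eta$.

**Lemma 5.3.** *Let $k\geq2$ and $w\colon S^k\to X$. Let $\square_1(s),\square_2(s)$, $s\in I$, be a motion of two disjoint boxes in the interior of $I^{k+1}$ which exchanges them. Let $f_s$ be a loop of maps to $X$, defined on the complement of the open boxes, which are based at a corner and equal $w$ on both $\partial\square_j(s)$. Then the loop $f_s|_{\partial I^{k+1}}$ represents $\pm v\circ\eta$ modulo $[\pi_2X,v]$, where $v$ is the based class of $w$ determined by $f_0$.*

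*Proof.* The complement deformation retracts onto the two inner spheres joined to the corner by arcs. So for fixed boxes, such a map amounts to a pair of whiskers for $w$. The complement is simply connected, so the homotopy class of each whisker is well defined and constant in $s$. As the boxes are exchanged, the two classes agree. We may thus assume that $w$ is based and that both are trivial.

All exchanging motions are homotopic, since $k+1\ge3$. Hence any two loops as in the statement differ by loops of whiskers. By (W) these change the outer loop by an element of $[\pi_2X,v]$.

So it suffices to compute one example. Let the boxes make a horizontal half-turn around each other. Let $f_s$ be the Pontryagin–Thom map of two vertical, constantly framed arcs from the boxes to the top face, followed by $w$. On the outer boundary, two constantly framed points make a half-turn. Their trace is a circle with self-linking number $\pm1$, which represents $\pm\eta$. ∎

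## 6. Graspers and the Taylor tower in dimension three

In this section $d=3$. Let $PB$ be the pure braid group on the strands $0,\dots,n$. Let $\mathrm{Brun}\subseteq PB$ consist of the braids that become trivial when any one strand is deleted.

The spaces $\mathcal B_S$ have contractible components, and hence so does any homotopy limit of them. In particular $\mathrm{Br}_n\simeq\mathrm{Brun}$. A grasper $G$ with a label $\beta\in\mathrm{Brun}$ therefore defines a morphism $\gamma_{G,\beta}$ of $\Pi_n$. Let $\mathcal S_n\subseteq\Pi_n$ be the subgroupoid generated by these morphisms and by isotopies.

Call a path between links a *braid path* if it is obtained by inserting into a cylinder a path in $\operatorname{holim}_{S\neq\emptyset}\mathcal B_S$ between two braids. It is determined up to homotopy by its ends, whose quotient is Brunnian. Straightening the first braid in the upper half of the cylinder shows:
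$$\text{every braid path is an isotopy, followed by a surgery, followed by an isotopy.}\tag{6.1}$$
This applies in particular to the inverse of a surgery.

### 6.1 Forests

A *forest* is a finite set of disjoint labelled graspers $(G_j,\beta_j)$ of degree $n$. Let $A^j$ be small simple systems around their strands, and put $A_i=\bigcup_jA_i^j$. The surgeries can be run independently, which gives a cube of points in $P_AE$. So they commute in $\Pi_n$, and their composite is the diagonal of the cube. We identify a forest with this morphism.

**Lemma 6.1.** *The following hold up to composing with an isotopy on the right.*

1. *The morphism of a forest is unchanged when the forest moves continuously. An isotopy followed by a forest is a forest.*
2. *$(G,\beta\beta')$ equals the forest formed by two horizontal slices of $G$ labelled $\beta$ and $\beta'$. Moreover, $(G,1)$ is the identity.*
3. *If $h$ is a diffeomorphism of $D$ permuting the $q_i$, then $(G\circ(h\times\mathrm{id}),\beta)$ equals $(G,h_*\beta)$.*

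*Proof.* A short motion of a forest gives a path in $E^A$ for a slightly enlarged $A$. This proves the first half of (1). For the second half, extend the isotopy to an ambient one and pull the forest back along it. Parts (2) and (3) hold because braid paths are determined by their ends. ∎

The space $Z$ is $n$-connected and the configuration space in (T2) has dimension $n+1$. So $\pi_0\mathsf F_{n+1}$ is the top compactly supported cohomology group of that space, with local coefficients $\pi_{n+1}Z$. It is generated by the images of $\pi_0L_A$ for simple $A$, and sections with disjoint supports add.

**Lemma 6.2.** *The obstruction class of a forest is the sum of those of its members. Every element of $\pi_0\mathsf F_{n+1}$ is the obstruction class of a forest.*

*Proof.* For the system $A$ of the forest, $\prod A_i$ is the disjoint union of the boxes $\prod_iA_i^{j_i}$. The section on one box is computed by restricting to a neighbourhood of the $n+1$ intervals involved. If all $j_i$ equal $j$, we get the section of the $j$-th surgery. Otherwise every cylinder loses a strand. The restricted point then comes from the total fibre of a cube of contractible spaces, namely products of components of trivial braids. So that section is null. This proves additivity.

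If $\partial M\neq\emptyset$, single surgeries generate each $\pi_0L_A$, by Lemmas 3.1, 4.2 and 5.1. If $M$ is closed, remove a small ball disjoint from $K$. The fibre of the induced map of spaces $Z$ is the analogous total fibre for $n+1$ punctures, so it is $(n+1)$-connected. Thus $\pi_{n+1}Z$ is unchanged, and the same conclusion holds.

Finally, inverting a label negates the class. Finitely many graspers can be made disjoint by putting their spines in general position and shrinking them. ∎

### 6.2 Passing a grasper through the link

Let $A$ be simple, and let $\omega$ be a path in $E^A(V)$ between the restrictions of $\gamma_0,\gamma_1\in E^A$. By (3.2) it determines a homotopy class of paths in $L_A$. Projecting to $T_{n+1}$ gives a morphism
$$\theta(\omega)\in\Pi_{n+1}(K_{\gamma_0},K_{\gamma_1}),$$
whose image in $\Pi_n$ is $\gamma_0^{-1}\gamma_1$.

There is a second description. The space $P_{A^+}E$ is the homotopy pullback of
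$$P_AE\to P_AE(V)\leftarrow E(V).$$
The path $\gamma_0^{-1}\gamma_1$, the path of endpoints of $\omega$, and the homotopy $\omega$ between them form a path in this pullback. It represents $\theta(\omega)$. To see this, apply $E\to T_{n+1}$; there $\omega$ lifts to $L_A$, and the path in the pullback is homotopic to the image of the path of endpoints of the lift.

The map $\theta$ respects concatenation, and sends paths in $E^A$ to isotopies. By the second description, $\theta(\omega)$ is unchanged if all members of $\omega$ are preceded by one fixed path between links in $P_AE$. Call $\omega$ *good* if $\theta(\omega)\in\mathcal S_{n+1}$.

**Lemma 6.3.** *If $G_s$ is a path of loose graspers whose ends are graspers, then $s\mapsto\gamma_{G_s,\beta}$ is good.*

*Proof.* We may deform the path, provided its ends remain graspers. By general position, the spine meets $K(C\setminus V)$ at finitely many times. At each such time it crosses the link transversely, at one point, with distinct tangent lines.

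Let $s_0$ be such a time and $G_{s_0}(q,0)$ the crossing point. Twist the cylinders about the spine near this point, and straighten them there. We can thus assume that $K$ runs vertically upwards through $(q,0)$ in the coordinates of $G_{s_0}$.

Near $G_{s_0}$, the loose graspers whose spine meets $K(C\setminus V)$ form a hypersurface with two connected sides. So, up to paths avoiding the hypersurface, we may replace the crossing by any other transverse crossing at $G_{s_0}$ in the same direction. We take $G_{s_0}\circ(j_s\times\mathrm{id})$, where $j_s$ is an isotopy of $D$ that is supported very near $q$ and pushes the spine across $q$.

Now shrink all cylinders towards their spines by product embeddings. The path becomes a concatenation of pieces of two kinds.

* A path of graspers. For such a piece, $\theta$ is an isotopy.
* A path $G'\circ(j'_s\times\mathrm{id})$. Here $G'$ is a grasper of degree $n+1$ whose extra strand lies in $K(C\setminus V)$, and the $j_s'$ are embeddings of discs that fix the other $n+1$ marked points.

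For a piece of the second kind, every embedding that occurs in the path in $P_{A^+}E$ is a braid in $G'$ with some strands deleted. So it is a braid path of degree $n+1$, and lies in $\mathcal S_{n+1}$ by (6.1). ∎

### 6.3 Cancellation

The description of $\mathrm{Brun}$ by commutators in the first part of the next proof is well known; see [LW11].

**Lemma 6.4.** *$\mathrm{Brun}$ lies in the $n$-th term of the lower central series of $PB$. It is generated by $[PB,\mathrm{Brun}]$ and the braids $\beta_\sigma$.*

*Proof.* Let $F_i\subset PB$ be the kernel of deleting strand $i$. This is a free group, and $F_0$ is free on $\mathsf x_1,\dots,\mathsf x_n$. The group $R_i=F_0\cap F_i$ is the normal closure of $\mathsf x_i$ in $F_0$, and by symmetry also in $F_i$.

Let $N_k$ be the product of all iterated commutator subgroups in which each of $R_1,\dots,R_k$ occurs once. We show by induction that $N_k=R_1\cap\dots\cap R_k$. Let $\epsilon$ be the endomorphism of $F_0$ that kills $\mathsf x_k$ and fixes the other generators. For $j<k$ it induces the identity on $R_j/[R_j,R_k]$. Expanding commutators, we see that it induces the identity on $N_{k-1}/N_k$. As it kills $R_k$, we get $N_{k-1}\cap R_k=N_k$.

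So $\mathrm{Brun}=N_n$, which gives the first claim. For $n\geq2$, repeated use of the three subgroups lemma now gives
$$\mathrm{Brun}=\prod_{i=2}^n[R_i,B_i],\qquad B_i=\bigcap_{j\neq i}F_j .$$

We prove the second claim by induction, the case $n=1$ being clear. The commutator defines a bimultiplicative pairing
$$R_i\times(B_i/\mathrm{Brun})\to\mathrm{Brun}/[PB,\mathrm{Brun}],$$
invariant under simultaneous conjugation by $PB$. Deleting strand $i$ identifies $B_i/\mathrm{Brun}$ with the Brunnian group of the other strands, on which $F_i$ acts trivially. So all $F_i$-conjugates of $\mathsf x_i$ pair in the same way, and the image is generated by the classes $[\mathsf x_i,b]$.

Every $PB$-conjugate of $\mathsf x_i$ is an $F_i$-conjugate, since pure braids send each free generator of $F_i$ to a conjugate of itself. Hence $b\mapsto[\mathsf x_i,b]$ is invariant under conjugation of $b$. By induction, its image is generated by those $\beta_\sigma$ with $\sigma(n)=i$. ∎

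**Proposition 6.5.** *Let $C$ be a union of arcs. If $\gamma\in\mathcal S_n$ and $o(\gamma)=0$, then $\gamma$ is the image of a morphism of $\mathcal S_{n+1}$.*

*Proof.* Write $\gamma\equiv\gamma'$ if $\gamma^{-1}\gamma'$ is the image of a morphism of $\mathcal S_{n+1}$. This equivalence relation preserves $o$, and is compatible with composition on the left.

Order the arcs, so that $C$ is totally ordered. By Lemma 6.1(3), we may assume that all graspers preserve orientation and have their strands in increasing order. The *class* of such a grasper is its type together with its decoration, where we slide the ends of the decorating paths along the link to the initial points of the arcs. Surgery along a disjoint grasper changes the link by a homotopy, so it does not change the class.

*(i) Up to $\equiv$, a member $G$ of a forest may be replaced by any grasper $G'$ of the same class that is disjoint from the other members.* Perform the other surgeries first. Slide $G$ along the resulting link, by an ambient isotopy preserving the link, until it has the same strands as $G'$. By Lemma 4.2 the two are now joined by a path of loose graspers. Apply Lemma 6.3.

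*(ii) Every morphism of $\mathcal S_n$ is $\equiv$ a forest.* By (6.1) and induction on word length, it suffices to treat $gf$, where $f$ is a forest and $g$ is an isotopy or a surgery. The first case is Lemma 6.1(1). In the second, use (i) to move the members of $f$, one at a time, off the cylinder of $g$. This is possible because every class has a representative avoiding finitely many given disjoint cylinders. Then $g$ and $f$ together form a forest.

*(iii) Two members of the same class with inverse labels may be deleted.* By (i) we can make them two slices of one cylinder. Then apply Lemma 6.1(2).

Now replace $\gamma$ by a forest. Factor each label using Lemma 6.4, and slice the cylinders accordingly. A factor $\alpha\beta\alpha^{-1}\beta^{-1}$ gives two members, labelled $\alpha\beta\alpha^{-1}$ and $\beta^{-1}$. Apply Lemma 6.1(3) to the first, with $h$ the mapping class inducing conjugation by $\alpha$. This changes its label to $\beta$ and preserves its class, so the pair can be deleted by (iii).

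All remaining labels are of the form $\beta_\sigma^{\pm1}$. By (3.4) and Lemma 5.1, the obstruction classes of single surgeries with labels $\beta_\sigma$, one for each class and each $\sigma$, form a basis of $\pi_0\mathsf F_{n+1}$. Since $o(\gamma)=0$, Lemma 6.2 shows that the members come in pairs as in (iii). So $\gamma\equiv\mathrm{id}$. ∎

### 6.4 Loops in the layer

**Proposition 6.6.** *Let $C$ be a union of arcs. The image of $\pi_1\mathsf F_{n+1}\to\pi_1(T_{n+1},K)$ lies in $\mathcal S_{n+1}$.*

*Proof.* By (3.4) it suffices to treat $L_A$ for a simple $A$. Let $\Lambda\subseteq\pi_1L_A=\pi_{n+2}Z$ be the preimage of $\mathcal S_{n+1}$; it is a subgroup. Fix an orientation-preserving grasper $G$ with strands in $A$, a label $\beta=\beta_\sigma$, and $v=\kappa(\gamma_{G,\beta})$. By Lemmas 5.1 and 5.2, it suffices to show that $\Lambda$ contains $[\pi_2X,v]$ and $v\circ\eta$.

We produce elements of $\Lambda$ as follows. Let $\delta\in E^A$ be a path from $K$ to a link $K^-$. Let $\gamma_s$ be a good loop for the base link $K^-$, such that $\delta\gamma_0$ lies in the base component of $E^A$. Then $\delta\gamma_s$ is a good loop, and we can join it to the basepoint within $E^A$. The loop $\kappa(\delta\gamma_s)$ is a translate of $\kappa(\gamma_s)$. So by Lemma 3.1 and the injectivity of $\pi_*Z\to\pi_*X$,
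$$\text{the class of }s\mapsto\kappa(\gamma_s)\text{ in }\pi_{n+2}X\text{ lies in }\Lambda.\tag{6.2}$$
Here $X$ is based at the image of a corner of $Q$, where all the links below agree.

Let $G_0,G_1,G_2,G_3$ be disjoint horizontal slices of $G$, listed from the bottom. Write $\mu_j$ for surgery along $G_j$ with label $\beta$.

*Whitehead products.* Take $\delta=\gamma_{G_0,\beta^{-1}}$. Then $\delta\mu_1$ is a braid path ending at a trivial braid, so it lies in the base component. Consider the map of fibrations
$$\begin{array}{ccc}\mathrm{Emb}(\mathbb B,\operatorname{int}M)&\xrightarrow{\ G'\mapsto G'\circ\kappa(\beta)\ }&\mathrm{Map}(S^{n+1},X)\\ \downarrow&&\downarrow\\ \mathrm{Emb}(\bigsqcup a_i,\operatorname{int}M)&\longrightarrow&X .\end{array}$$
The lower map has homotopy fibre $(S^2)^{n+1}$, so every $\alpha\in\pi_2X$ lifts along it. As in the proof of Lemma 4.2, the boundary of a lift is a loop of loose graspers on $K^-$, based at $G_1$. The corresponding loop of surgeries is good by Lemma 6.3. By (4.1) and (W), its class is $\pm[\alpha,v]$. So $[\alpha,v]\in\Lambda$ by (6.2).

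*The Hopf map.* Take $\delta=\gamma_{G_0,\beta^{-2}}$, and consider the loop
$$\mu_2\mu_1\ \rightsquigarrow\ \mu_2\mu_3\ \rightsquigarrow\ \mu_1\mu_2\ \rightsquigarrow\ \mu_2\mu_1 .$$
Its three stages are as follows.

1. Move $G_1$ to $G_3$ through loose graspers on the link obtained from $K^-$ by $\mu_2$. Such a path exists by Lemma 4.2.
2. Slide both cylinders down inside $G$.
3. Reverse the order of two disjoint surgeries, using the square of Section 6.1.

The first stage is good by Lemma 6.3, and the other two lie in $E^A$. So (6.2) applies to this loop $\gamma_s$.

The tracks of the two cylinders join up to one loop $G_1\to G_3\to G_2\to G_1$ in $\mathrm{Emb}(\mathbb B,\operatorname{int}M)$, which is equivalent to the frame bundle of $M$. The midpoint of strand $0$ travels along the $0$-th interval and returns inside $G$, so it traces a null-homotopic loop in $M$. Hence the loop of cylinders comes from $\pi_1SO(3)$. By the last claim of Lemma 4.2, we may choose the first stage so that it is null-homotopic.

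Let each surgery take place during a subinterval in the interior of $I$. As in the proof of (4.1), $\kappa(\gamma_s)$ extends to a map $f_s$ on the complement of two boxes in $Q\times I$. Each box is the product of the strands of one cylinder with its time interval. In the first two stages the time intervals are disjoint, and we use the two extensions one after the other. In the third stage the time intervals pass each other, but the cylinders are disjoint. There each surgery acts only on the points lying in its own cylinder, using its own extension of $u$.

Throughout, the boxes are disjoint, and on the box of a cylinder $G'$ the map $f_s$ has boundary value $G'\circ\kappa(\beta)$. The box that starts as the earlier one, over $G_2$, ends as the later one, over $G_1$, and vice versa. So the boxes are exchanged.

Since the loop of cylinders is null-homotopic, homotopy extension lets us deform $f_s$ so that both inner boundary values are one fixed map. Lemma 5.3 shows that $\kappa(\gamma_s)$ represents $\pm v\circ\eta$ modulo $[\pi_2X,v]$. Hence $v\circ\eta\in\Lambda$. ∎

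## 7. Proofs of the main results

### 7.1 Theorem 1.1(2) for unions of arcs

We show that $\mathcal S_n=\Pi_n$ by induction on $n$. By (6.1), inverses of surgeries are not needed as generators.

For $n=1$, a generic path of immersions consists of isotopies and crossing changes. Each crossing change can be placed in a cylinder in which both branches are upward graphs. The spaces of such graphs, with intersections allowed, are convex. So in $P_A\mathrm{Imm}\simeq T_1$ the crossing change is homotopic to the braid path with the same ends. Thus $\mathcal S_1=\Pi_1$.

Assume that $\mathcal S_n=\Pi_n$, and let $\gamma$ be a morphism of $\Pi_{n+1}$. Its image in $\Pi_n$ lies in $\mathcal S_n$ and has trivial obstruction class. By Proposition 6.5 it is also the image of some $\gamma'\in\mathcal S_{n+1}$. The loop $\gamma\gamma'^{-1}$ is then trivial in $T_n$, so it comes from $\pi_1\mathsf F_{n+1}$. It lies in $\mathcal S_{n+1}$ by Proposition 6.6, and therefore so does $\gamma$. ∎

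### 7.2 Theorem 1.1 in general

*Part (2).* Suppose that $C$ has $c$ circles. Let $O\subset C$ consist of one small closed interval in each circle, and put $C^\circ=C\setminus\operatorname{int}O$. Let $M^\circ$ be the complement of small open balls around the arcs $K(O)$. Let $T_n^O$ be the $n$-th Taylor approximation of the functor $U\mapsto E(U\cup O)$ on $C^\circ$.

The projection of the tower factors as
$$T_{n+c}\to T_n^O\to T_n .$$
The first map exists because $E(U\cup O)\simeq T_{n+c}(U\cup O)$ when $U$ is a collar together with at most $n$ intervals. The second exists because $U\mapsto T_n(U\cup O)$ is polynomial of degree $\le n$.

Restriction to $O$ gives a fibre sequence
$$T_n(C^\circ,M^\circ)\to T_n^O\to\mathrm{Emb}(O,\operatorname{int}M).$$
By isotopy extension, a path in $T_n^O$ from $K$ to another link is homotopic to a path between links in the fibre, followed by an isotopy. By naturality, the map from the fibre to $T_n$ sends surgeries to surgeries. So Section 7.1 shows that every morphism of $\Pi_n$ which lifts to $T_n^O$ lies in $\mathcal S_n$.

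This applies to every morphism that lifts to $\Pi_{n+c}$. It also applies to the image of a surgery of degree greater than $n$, as we may choose $O$ away from its cylinder.

Now let $\gamma$ be any morphism of $\Pi_n$. By Lemma 6.2 and (3.1), it is a forest of degree $n$ followed by the image of a morphism of $\Pi_{n+1}$. Repeating this, we write $\gamma$ as a product of images of forests of degrees $n,\dots,n+c-1$ and of a morphism of $\Pi_{n+c}$. Each factor lies in $\mathcal S_n$.

*Part (1).* For $n=1$ this is general position. Let $y\in T_{n+1}$. By induction its image in $T_n$ is joined to a link $K$, so $y$ defines a point of $\mathsf F_{n+1}$ for this basepoint. By Lemma 6.2, that point lies in the component of a forest. Thus $y$ is joined to the resulting link.

*Part (3).* The set $\pi_1(T_n,E)$ consists of the morphisms of $\Pi_n$ starting at $K$, modulo isotopies on the right. By (3.1) and part (2), two of them have the same obstruction class if and only if they differ by isotopies and surgeries of degree $n+1$. Every class is attained by a forest, by Lemma 6.2. ∎

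### 7.3 Theorem 1.2

Let $\mathcal G$ be the disjoint union of the spaces $\mathcal G^\flat$ for the systems $A^\nu$ of (3.4). Define $\mathfrak r_n$ by $(G,b)\mapsto\gamma_{G,b}$, where $b$ runs through the spheres $\beta_\sigma$.

Since $n\geq2$ and $d\geq4$, we have $2n(d-3)-1\geq(n+1)(d-3)$. So in the required range we may replace the wedge over types by a product, and apply the Freudenthal theorem. Put $k=n(d-2)+1$. By Lemma 3.1, it suffices to show for one type that the adjoint map
$$\mathcal G^\flat_+\wedge\bigvee S^k\to Z$$
is $(n+1)(d-2)$-connected. We may compute its effect on homotopy groups inside $\pi_*X$. By Lemma 5.1, after a self-equivalence of the wedge of spheres, the classes $\kappa(\beta_\sigma)$ become the multilinear Hall words $w$ in the meridian spheres of $\mathbb B$. By (4.1), the map is then $G\mapsto G\circ w$.

Choose a $(d-3)$-connected map $\Gamma\to\mathcal G^\flat$ from a CW complex of dimension at most $d-3$. The image under $G$ of the $i$-th meridian sphere is described by a whisker in $N$ and a normal frame of strand $i$, which we view in $O(d-1)$.

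The inclusion $M\to N$ is $(d-2)$-connected, and $O(d-2)\to O(d-1)$ is $(d-3)$-connected. So over $\Gamma$ we can deform the whiskers into $M$ and the frames into $O(d-2)$. The family of $i$-th meridians then becomes the suspension of a map $\Gamma_+\wedge S^{d-2}\to W_i$, followed by $\Sigma W_i\to N$.

By naturality of Whitehead products, the restriction of our map to $\Gamma$ is a composite
$$\bigvee_w\Gamma_+\wedge S^k\longrightarrow\bigvee_wY_+\wedge S^k\longrightarrow Z .$$
The first map is a fibrewise orthogonal self-homeomorphism followed by the map induced by $\Gamma\to Y$. By Lemma 4.2 it is $(k+d-3)$-connected, and $k+d-3=(n+1)(d-2)$. The second map is $(n+1)(d-2)$-connected by (3.3). The map $\Gamma_+\wedge S^k\to\mathcal G^\flat_+\wedge S^k$ has the same connectivity, so the claim follows. For $m<d-3$ we put
$$\mathfrak r_n^m=(\mathfrak r_n)_*\circ(\mathrm{ev}^{rel}_{n+1}\circ\mathfrak r_n)_*^{-1}.$$

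For the last assertion take $C=D^1$, $M=D^d$, $n=2$ and $m=d-2$. The connecting map
$$\pi_{3(d-3)+1}\mathsf F_3\to\pi_{3(d-3)}\mathsf F_4\cong\mathbb Z^2$$
vanishes on the image of $\mathrm{ev}_3^{rel}$. Its cokernel has rank one for both parities of $d$ ([SS02, Con08]; see the tables in [Kos24b, §1]). So the connecting map is nonzero, and $\mathrm{ev}_3^{rel}$ is not onto. ∎

### 7.4 The corollaries

*Proof of Corollary 1.3.* We first check that the map is well defined. $C_n$-equivalence is generated by isotopies and simple $C_n$-moves [Hab00, §3]. Such a move replaces a trivial tangle of $n+1$ strings in a ball by another tangle, and the two become isotopic relative to the boundary when any string is deleted.

The space of tangles isotopic to a given trivial one is contractible. Indeed, it is an orbit of $\mathrm{Diff}_\partial(D^3)$ whose stabiliser is equivalent to the diffeomorphism group of a handlebody relative to its boundary, and both groups are contractible [Hat76, Hat83]. So the two links come from a homotopy limit of contractible spaces that maps to $P_AE$. They are therefore joined in $T_n$.

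Surjectivity is Theorem 1.1(1). If two links are joined in $T_n$, then by Theorem 1.1(2) and Lemma 6.4 they differ by isotopies and by insertions of elements of the $n$-th lower central subgroup of a pure braid group. Such links are $C_n$-equivalent [Hab00, §5].

For the second statement, apply the first in degree $n+1$ and use the exact sequence $\pi_1T_n\to\pi_0\mathsf F_{n+1}\to\pi_0T_{n+1}$. ∎

*Proof of Corollary 1.4.* Long knots modulo $C_n$-equivalence form an abelian group, and the projection to it is a universal additive invariant of type $\le n-1$ [Hab00, Thm. 6.17]. Moreover, two knots are $C_n$-equivalent exactly when all invariants of type $\le n-1$ agree on them [Hab00, §6; Gus00]. Corollary 1.3 identifies this projection with $\pi_0\mathrm{ev}_n$. The identification is an isomorphism for any group structure on $\pi_0T_n$ that makes $\pi_0\mathrm{ev}_n$ additive, such as that of [BCKS17]. ∎
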